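\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\bb}{b^{(2)}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tor}{Tor}

\title{On finite presentability in geometric dimension 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a group of geometric dimension at most $2$ whose second $L^2$-Betti number vanishes is coherent. This proves a conjecture going back to Gromov and Wise. The proof rests on a constraint satisfied by every aspherical presentation of a group of type $FP_2$. The same constraint shows that certain Bestvina--Brady groups, extended by $\Z$, have cohomological dimension $2$ and geometric dimension $3$.
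\end{abstract}

Write $\cd(G)$ and $\gd(G)$ for the cohomological and geometric dimensions of a group $G$. By theorems of Eilenberg--Ganea, Stallings and Swan, they can differ only when $\cd(G)=2$ and $\gd(G)=3$ (see \cite{Bro}, Chapter VIII). The classical candidates are the Bestvina--Brady groups, or Artin kernels, $\Gamma_K$ of finite acyclic, non-contractible flag $2$-complexes $K$ \cite{BB}. Such a group acts freely and cocompactly on an acyclic $2$-complex, yet is not finitely presented. Crisp \cite{Cr} showed that $\Gamma_K$ has no proper semi-simple action on a $2$-dimensional CAT(0) space if $K$ is not aspherical, and left its geometric dimension open. A recent preprint of OpenAI \cite{OA} shows, by a degree argument in $SU(2)$, that one of these groups has geometric dimension $3$. Thus a $2$-dimensional classifying space is strictly more than a resolution of length $2$. The theme of this paper is that it can turn homological finiteness into finite presentability.

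A group is \emph{coherent} if all its finitely generated subgroups are finitely presented. Our main result (Theorem \ref{main}) is that \emph{every group $G$ with $\gd(G)\le2$ and $\bb_2(G)=0$ is coherent}. This is Conjecture 3 of Jaikin-Zapirain and Linton \cite{JL}. It originates in work of Wise and a suggestion of Gromov; see \cite{Wi}, Sections 16--17, and \cite{FLS}, Conjecture 1.1.

The closest earlier result is that of \cite{JL}: if $G$ is locally indicable, $\cd(G)=2$ and $\bb_2(G)=0$, then the finitely generated subgroups of $G$ are of type $FP_2$. The Artin kernels show that this property is weaker than finite presentability. The gap had been closed for hyperbolic groups by Gersten \cite{Ge}, and for groups with a suitable hierarchy, such as one-relator groups, in \cite{JL}. The conjecture was also known for virtually RFRS groups (see \cite{FLS}) and for residually poly-$\Z$ groups \cite{FS}. We assume no hierarchy, curvature condition or residual property.

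The proof has two parts. Theorem \ref{criterion} applies to any group of type $FP_2$ with an aspherical presentation, finite or not. It says that finitely many of the relators imply all the relations among a given finite set of generators, as far as a certain class of division rings can detect. As in \cite{OA}, the starting point is that all but finitely many relators are homologically independent. In place of degree theory we use a descent through infinite cyclic covers. The second part removes what division rings cannot see, namely finitely generated subgroups with finite abelianization. For this we show that the $L^2$-ranks of a matrix over groups approximating $G$ are eventually constant (Proposition \ref{stable}).

Theorem \ref{criterion} also gives new groups with $\cd=2$ and $\gd=3$ (Corollary \ref{example}). They have the form $\Gamma_L\rtimes\Z$, where $L$ is an infinite, aspherical, acyclic $2$-complex. The method says nothing about $\Gamma_K$ for finite acyclic $K$, because $\pi_1(K)$ is then finitely generated and perfect. We do not know whether $\gd$ can be replaced by $\cd$ in Theorem \ref{main}.

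\section{Some linear algebra over group rings}\label{algebra}

Modules are left modules unless otherwise stated, and matrices act on row vectors. Chains have rational coefficients unless others are shown. We write $\eps$ for the augmentation of $\Q G$ and $I_G$ for its kernel.

We refer to \cite{Lu}, Chapters 6 and 8, for the algebra $\U(G)\supset\Q G$ of affiliated operators and the von Neumann rank $\rk_G$ of matrices over it. This rank is faithful, and does not change on passing to a larger group. The rows of a matrix are independent over $\U(G)$ exactly when their number equals the rank. A square matrix of full rank is invertible. The rank of an idempotent matrix over $\Q G$ is the sum of the coefficients of $1$ in its diagonal entries.

If $\cd_\Q(G)\le2$, then $H_2(G;-)$ is left exact and $H_2(G;\U(G))$ is a submodule of a free module. So $\bb_2(G)=0$ if and only if $H_2(G;\U(G))=0$. This condition passes to subgroups $H$, since $\U(H)\otimes_{\Q H}\Q G$ embeds in $\U(G)$.

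A group is \emph{locally indicable} if each nontrivial finitely generated subgroup maps onto $\Z$. We use four known theorems.

\begin{itemize}
\item[(A)] If $G$ is locally indicable, the division closure $D$ of $\Q G$ in $\U(G)$ is a division ring (\cite{JLA}, Theorem 1.1).

\item[(B)] Such a group has a right-invariant order for which the right action of $\Q G$ on the space $\Q((G))$ of series with well-ordered support extends to $D$ (\cite{Gr}, Theorem 8.1 and Corollary 8.3; see \cite{JL}, Section 2.3).

\item[(C)] If $G$ is torsion-free and $\cd_\Q(G)\le2$, the Hattori--Stallings rank of a finitely generated projective $\Q G$-module is concentrated at the identity \cite{Ec}. Hence $\rk_G(p)=\rk\eps(p)$ for every idempotent matrix $p$ over $\Q G$.

\item[(D)] Let $\rho$ assign non-negative integers to matrices over a ring $R$, with $\rho(0)=0$, $\rho(1)=1$, $\rho(BC)\le\min(\rho(B),\rho(C))$ and
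\[
\rho\begin{pmatrix}B&*\\0&C\end{pmatrix}\ \ge\ \rho\begin{pmatrix}B&0\\0&C\end{pmatrix}=\rho(B)+\rho(C).
\]
Then $\rho$ is the rank function of a homomorphism from $R$ to a division ring \cite{Ma}.
\end{itemize}

Call a group $G$ \emph{rank dominant} if $\Q G$ embeds in a division ring $\E$ such that $\rk_\E(B)\ge\rk\eps(B)$ for every matrix $B$ over $\Q G$. Our supply of such groups comes from the following Proposition. Its proof adapts the series argument of \cite{JL} and the theory of Sylvester domains \cite{DS}. For related results on free-by-cyclic and $3$-manifold groups see \cite{HL,SP}.

\begin{prop}\label{field}
Let $G$ be locally indicable, with $\cd_\Q(G)\le2$ and $\bb_2(G)=0$. Then $\Q G$ embeds in a division ring $\E$ with the following property. Every matrix $B$ over $\Q G$ factors over $\Q G$ as $B=B_1pB_2$, where $p$ is idempotent and $\rk_G(p)\le\rk_\E(B)$. In particular $\rk_\E\ge\rk_G$, and $G$ is rank dominant.
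\end{prop}

\begin{proof}
Put $R=\Q G$, a ring of global dimension at most $2$. Let $D$ be as in (A), and write $\chi(M)=\dim_D D\otimes_RM$.

We first show that $\Tor_2^R(D,M)=0$ for every module $M$. This group is $H_2(G;D\otimes_\Q M)$, where $(x\otimes m)g=xg\otimes g^{-1}m$. By (B), the right module $D$ embeds in $\Q((G))$; write $x\mapsto\sum x_gg$. For each linear functional $\lambda$ on $M$, the formula
\[
x\otimes m\ \longmapsto\ \sum_g x_g\,\lambda(gm)\,g
\]
defines a $G$-map $D\otimes_\Q M\to\Q((G))$, and these maps are jointly injective. Now $\Q((G))$ is a $D$-vector space, so $H_2(G;\Q((G)))=0$. The claim follows, since $2$-cycles are computed in a projective resolution of length $2$.

Next, a projective module $Q$ with $\chi(Q)<\infty$ is finitely generated. Indeed, realize $Q$ as a summand of a free module. Only finitely many coordinates are nonzero on $D\otimes Q$, and hence on $Q$. So $Q$ is a retract of a finitely generated free module.

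Let $M$ be a finitely generated submodule of a projective module. Then $M$ has projective dimension at most $1$, and $\Tor_1^R(D,M)=0$ by the first step. By the second step there is an exact sequence
\begin{equation}\label{res}
0\to P_1\to P_0\to M\to0
\end{equation}
with $P_0,P_1$ finitely generated projective, and it stays exact on tensoring with $D$. By symmetry, the same holds for right modules.

For a matrix $B$ with $n$ columns, let $\rho(B)$ be the least value of $\chi(M)$ over finitely generated submodules $M\le R^n$ containing the rows of $B$. We check the conditions in (D). If $M$ contains the rows of $B$ then $MC$ contains those of $BC$, and $\chi(MC)\le\chi(M)$. Also the rows of $BC$ are combinations of the rows of $C$. This gives the inequality for products. Clearly $\rho$ is subadditive on diagonal sums.

Suppose that $M\le R^n\oplus R^{n'}$ is finitely generated and contains the rows of $\left(\begin{smallmatrix}B&*\\0&C\end{smallmatrix}\right)$. Its projection $M''$ to $R^n$ contains the rows of $B$, and the kernel $M'$ of this projection contains those of $C$. By (\ref{res}), $M''$ is finitely presented, so $M'$ is finitely generated. Since $\Tor_1^R(D,M'')=0$, we have
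\[
\chi(M)=\chi(M')+\chi(M'')\ge\rho(B)+\rho(C).
\]
Thus $\rho=\rk_\E$ for a homomorphism from $R$ to a division ring $\E$.

Finally, choose $M$ realizing $\rho(B)$ and dualize (\ref{res}). Let $J$ be the image of $P_0^*\to P_1^*$. Its kernel $M^*$ is finitely generated projective, with $\chi(M^*)=\chi(P_0)-\chi(J)$. The map $P_0^*\otimes D\to P_1^*\otimes D$ is onto, so $\chi(J)\ge\chi(P_1)$. Hence $\chi(M^{**})=\chi(M^*)\le\chi(M)$. The inclusion $M\to R^n$ factors through the projective module $M^{**}$, which gives $B=B_1pB_2$.

It follows that $\rho\ge\rk_G$, so $R$ embeds in $\E$. By (C),
\[
\rk\eps(B)\le\rk\eps(p)=\rk_G(p)\le\rho(B).\qedhere
\]
\end{proof}

The next two lemmas are forms of the tower argument (compare \cite{Ho,HS}). Both depend on an observation of Adams \cite{Ad}:
\begin{equation}\label{adams}
\begin{gathered}
\text{a map of free $\Q[t^{\pm1}]$-modules is injective}\\
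\text{if it is injective modulo $t-1$.}
\end{gathered}
\end{equation}
To see this, divide an element of the kernel by the largest possible power of $t-1$.

For a group $A$, let $\rad(A)$ be the union of its finitely generated subgroups with finite abelianization. Any two such subgroups generate a third. So $\rad(A)$ is a normal subgroup, and $H_1(\rad(A);\Q)=0$.

\begin{lem}\label{tower}
\begin{itemize}
\item[\rm(i)] The group $A/\rad(A)$ is locally indicable.
\item[\rm(ii)] Let $V$ be a connected $2$-complex and $\psi:\pi_1(V)\to\Lambda$ a homomorphism with $H_2(V;\U(\Lambda))=0$. Then $\psi$ is trivial on $\rad(\pi_1V)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Suppose that $Q\le A$ is finitely generated and that its image in the quotient has finite abelianization. There is a finitely generated $P\le\rad(A)$, with finite abelianization, such that each generator of $Q$ has a positive power in $[Q,Q]P$. Then $\langle P,Q\rangle$ has finite abelianization, so $Q\le\rad(A)$.

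(ii) We may take $V$ to be simplicial. Let $P\le\pi_1(V)$ be finitely generated with finite abelianization. Finitely many relations of $P$ already make the abelianization finite. So there is a finite connected complex $X$ with $b_1(X)=0$ and a simplicial map $X\to V$ carrying $\pi_1(X)$ onto $P$. Let $V_0$ be its image.

Whenever $b_1(V_i)>0$, lift $X$ to a connected infinite cyclic cover of $V_i$, and let $V_{i+1}$ be the image of the lift. Then $V_{i+1}$ has more vertices than $V_i$, for otherwise the cover would have a section. So we reach a complex $V_n$ with $b_1(V_n)=0$, and hence with Euler characteristic at least $1$.

The vanishing of $H_2(-;\U(\Lambda))$ passes to subcomplexes, and to infinite cyclic covers by (\ref{adams}). So it holds for $V_n$. Computing the Euler characteristic with these coefficients gives $\dim H_0(V_n;\U(\Lambda))\ge1$. This dimension is $1/|H|$, where $H$ is the image of $\pi_1(V_n)$ in $\Lambda$. Thus $H$ is trivial, and it contains $\psi(P)$.
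\end{proof}

Let $P$ be a free $\Q A$-module with a chosen basis. We call the $A$-translates of the basis elements \emph{cells}. For $V\le A$, the space $P_V=\Q\otimes_{\Q V}P$ has the $V$-orbits of cells as a basis.

\begin{lem}\label{descent}
Let $f:P\to P'$ be a map of free $\Q A$-modules such that $f_A:P_A\to P'_A$ is injective. Let $C$ be a finite set of cells of $P$, and $U\le A$ a finitely generated subgroup. Then there is a finitely generated subgroup $V\ge U$ such that
\begin{itemize}
\item[\rm(i)] $f_V$ is injective on the span of the image of $C$, and
\item[\rm(ii)] every homomorphism $V\to\Z$ which vanishes on $U$ is trivial.
\end{itemize}
\end{lem}

\begin{proof}
Let $C'$ be the set of cells occurring in $f(C)$. Let $T$ be the finite set of $a\in A$ such that $aC$ meets $C$ or $aC'$ meets $C'$. Whether a subgroup $V$ satisfies (i) depends only on $V\cap T$. In particular $\langle U,T\rangle$ satisfies (i), because $A$ does.

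Among the subgroups $V=\langle U,T'\rangle$ with $T'\subset T$ which satisfy (i), choose one with $V\cap T$ as small as possible. Suppose that $\phi:V\to\Z$ is onto and vanishes on $U$, and put $N=\ker\phi$. The image of $C$ generates a free $\Q[V/N]$-submodule of $P_N$, whose reduction modulo $t-1$ is the span of the image of $C$ in $P_V$. By (\ref{adams}), $N$ satisfies (i). Hence so does $\langle U,N\cap T\rangle$, which meets $T$ in $N\cap T$. This is a proper subset of $V\cap T$, a contradiction.
\end{proof}

\begin{remark}
If $A$ is locally indicable and $U=1$, then $V=1$, and we conclude that $f$ is injective. This special case is a theorem of Howie and Schneebeli \cite{HS}.
\end{remark}

We can now prove the main tool. It is a Freiheitssatz in which the kernel of a derivation plays the part of a free factor. Recall that a derivation is a map $d:A\to M$ with $d(ab)=d(a)+a\,d(b)$.

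\begin{prop}\label{frei}
Let $\delta:P_1\to P_0$ be a map of free $\Q A$-modules with cokernel $M$, and let $d:A\to M$ be a derivation. Let $w_j$ $(j\in J)$ be elements of $A$, and let $m_j\in P_0$ represent $d(w_j)$. Extend $\delta$ to a map
\[
f:P_1\oplus\bigoplus_{j\in J}\Q A\,x_j\to P_0,\qquad f(x_j)=m_j,
\]
and suppose that $f_A$ is injective. If $\gamma$ lies in the normal closure of the $w_j$ and $d(\gamma)=0$, then $\theta(\gamma)=1$ for every homomorphism $\theta$ from $A$ to a rank dominant group.
\end{prop}

\begin{proof}
We regard $\theta$ as a map from $\Q A$ to a division ring $\E$, with $\rk_\E\theta(B)\ge\rk\eps(B)$ for all $B$. Write $\gamma=u_1^{\pm1}\cdots u_m^{\pm1}$, where $u_i=g_iw_{j_i}g_i^{-1}$, and put $c_i=g_ix_{j_i}$.

Call a finitely generated subgroup $U$ \emph{tight} if it contains all the $u_i$ and they span $H_1(U;\Q)$. The subgroup $\langle u_1,\dots,u_m\rangle$ is tight. Choose a tight subgroup $U$ for which the number $n$ of $U$-orbits among the cells $c_i$ is least. Renumber so that $c_1,\dots,c_n$ represent these orbits. If $c_i$ and $c_k$ lie in the same orbit, then $u_i$ and $u_k$ are conjugate in $U$. So $u_1,\dots,u_n$ span $H_1(U;\Q)$.

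The module $W=I_U\big/\sum_{i\le n}\Q U(u_i-1)$ is therefore finitely generated and satisfies $W=I_UW$. Its generators satisfy a square system of relations whose matrix has augmentation the identity. This matrix is invertible over $\E$, so $\E\otimes_{\Q U}W=0$. Hence, for some $\lambda_i\in\E$,
\begin{equation}\label{span}
1\otimes(\gamma-1)=\sum_{i\le n}\lambda_i\otimes(u_i-1)\qquad\text{in }\E\otimes_{\Q U}I_U .
\end{equation}

We will show that every $\lambda_i$ is zero. The element $d(u_i)$ is represented by $y_i=f(c_i)+(1-u_i)z_i$, where $z_i$ represents $d(g_i)$. Apply to (\ref{span}) the map $I_U\to M$ sending $u-1$ to $d(u)$. Since $d(\gamma)=0$, we obtain
\begin{equation}\label{dep}
\sum_{i\le n}\lambda_i\otimes y_i=\sum_s\mu_s\otimes f(b_s)\qquad\text{in }\E\otimes_{\Q U}P_0,
\end{equation}
for finitely many cells $b_s$ of $P_1$ and elements $\mu_s\in\E$.

Let $V\ge U$ be given by Lemma \ref{descent} for the set of all the $c_i$ and $b_s$. By (ii), $V$ is tight. By the minimality of $n$, the cells $c_1,\dots,c_n$ still lie in distinct $V$-orbits. Map (\ref{dep}) to $\E\otimes_{\Q V}P_0$. After collecting terms on the right, we may assume that the $b_s$ also lie in distinct $V$-orbits.

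In $(P_0)_V$ the element $y_i$ equals $f(c_i)$. So by (i), the $y_i$ with $i\le n$ and the $f(b_s)$ have independent images in $(P_0)_V$. Since $P_0$ is free over $\Q V$, the rank inequality shows that they are independent in $\E\otimes_{\Q V}P_0$. Thus all $\lambda_i=0$. Applying the inclusion $I_U\to\Q U$ to (\ref{span}) gives $\theta(\gamma)-1=0$.
\end{proof}

\section{Application to Artin kernels}\label{kernels}

Let $G$ be a group with $\gd(G)\le2$ and a finite generating family $S$. Take a $2$-dimensional $K(G,1)$, collapse a maximal tree, and adjoin the generators $S$ with defining relators. This gives an aspherical presentation complex $Z$, possibly infinite, containing the rose $Z_0$ on $S$. We write $Z_i$ for finite subcomplexes containing $Z_0$, and $Y_i$ for their preimages in the universal cover $Y$. Thus $Y_0$ is a Cayley graph, each $Y_i$ is connected, and $G$ is the direct limit of the groups $\pi_1(Z_i)$.

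The relative boundary map $\dbar:C_2(Y)\to C_1(Y,Y_0)$ is a surjection onto a free module. So its kernel $R_S$ is a direct summand of $C_2(Y)$. As $Y$ is acyclic, $\partial$ maps $R_S$ isomorphically to the relation module $H_1(Y_0)$. Hence $G$ is of type $FP_2$ over $\Q$ exactly when $R_S$ is finitely generated. Suppose that this is so.

Choose $Z_1$ with $R_S\subset C_2(Y_1)$, and a projection $r$ of $C_2(Y_1)$ onto $R_S$. It is given by a finite matrix over $\Q G$, whose entries we lift to $\Q\pi_1(Z_1)$. The identities
\begin{equation}\label{local}
r^2=r,\qquad \dbar\circ r=0
\end{equation}
amount to finitely many equations in $\Q G$. We fix $Z_2\supset Z_1$ so large that they hold over $\Q\pi_1(Z_2)$.

Now let $Z'$ be any subcomplex containing $Z_2$, let $\widehat Z'$ be a regular cover of it, and let $\widehat Z_i$ denote the preimage of $Z_i$. The lifted matrix defines an endomorphism $r$ of $C_2(\widehat Z')$, which we take to be zero on the $2$-cells outside $\widehat Z_1$. It satisfies (\ref{local}). Put
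\begin{equation}\label{delta}
\delta=(\dbar,r):\ C_2(\widehat Z')\longrightarrow C_1(\widehat Z',\widehat Z_0)\oplus C_2(\widehat Z_1).
\end{equation}
For $\widehat Z'=Y$ this map is injective, because $r$ is the identity on $\ker\dbar$.

\begin{thm}\label{criterion}
Let $G$ be a group of type $FP_2$ over $\Q$ with $\gd(G)\le2$, and let $Y_0\subset Y_2$ be as above. Then every homomorphism from $\pi_1(Y_2)$ to a rank dominant group is trivial on the image of $\pi_1(Y_0)$.
\end{thm}

\begin{proof}
Let $Z'$ be the union of $Z_2$ and the $1$-skeleton of $Z$, let $Y'$ be its preimage in $Y$, and put $A=\pi_1(Y')$. The given homomorphism extends to $A$, which has $\pi_1(Y_2)$ as a free factor. Let $\widehat Z'$ be the universal cover of $Z'$, with base vertex $o$. Regard (\ref{delta}) as a map of free $\Q A$-modules, and let $M$ be its cokernel.

For $a\in A$, choose an edge path $\sigma$ from $o$ to $ao$, and let $d(a)\in M$ be the class of $(\sigma,0)$. Two choices of $\sigma$ differ by a boundary $\partial c$, and $(\dbar c,0)=\delta(c-rc)$ by (\ref{local}). So $d$ is well defined. It is a derivation, and it vanishes on the image of $\pi_1(Y_0)$.

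The boundaries $w_j$ of the $2$-cells of $Y$ outside $Y'$ normally generate $A$. Represent $d(w_j)$ by $m_j=(\sigma_j,0)$, where $\sigma_j$ is a lift of the based loop $w_j$. In the notation of Proposition \ref{frei}, the map $f_A$ is then precisely the map (\ref{delta}) for $Y$. This is injective, so the Proposition applies to every loop in $Y_0$.
\end{proof}

Countable locally free groups satisfy the hypotheses of Proposition \ref{field}, so they are allowed as kernels in the following.

\begin{corollary}\label{limits}
Let $G$ be the direct limit of a sequence of epimorphisms $\Lambda_1\to\Lambda_2\to\cdots$ of finitely generated groups. Suppose that the kernel of each $\Lambda_i\to G$ is nontrivial and rank dominant. If $G$ is of type $FP_2$ over $\Q$, then $\gd(G)\ge3$.
\end{corollary}

\begin{proof}
Suppose that $\gd(G)\le2$, and let $S$ be a finite generating family of $\Lambda_1$. Since $\pi_1(Z_2)$ is finitely presented, its map to $G$ lifts to some $\Lambda_i$, compatibly with $S$. The lift maps $\pi_1(Y_2)$ into the kernel of $\Lambda_i\to G$, and maps $\pi_1(Y_0)$ onto it. This contradicts Theorem \ref{criterion}.
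\end{proof}

Let $L$ be a flag complex and $A_L$ its right-angled Artin group. The Artin kernel $\Gamma_L$ is the kernel of the homomorphism $A_L\to\Z$ sending every generator to $1$. A group acting on $L$ also acts on $\Gamma_L$, and one may form the semidirect product, as in \cite{LN}.

\begin{corollary}\label{example}
Let $L$ be an acyclic flag $2$-complex on which $\Z$ acts freely and cocompactly. Suppose that $\pi_1(L)$ has a nontrivial homomorphism to a rank dominant group. Then $G=\Gamma_L\rtimes\Z$ is of type $FL$, with $\cd(G)=2$ and $\gd(G)=3$.
\end{corollary}

\begin{proof}
The group $A_L\rtimes\Z$ acts on the standard $3$-dimensional CAT(0) cube complex $\Omega$ of $A_L$. There are finitely many orbits of cubes, and cubes of positive dimension have trivial stabilizers. The subgroup $G$ preserves the height function $h$, and acts freely and cocompactly on the $2$-complex $X=h^{-1}(\frac12)$. All ascending and descending links are copies of $L$, so $X$ is acyclic by the Morse lemma of \cite{BB}, Section 2. Hence $G$ is of type $FL$, with $\cd(G)\le2$ and $\gd(G)\le3$. It remains to exclude $\gd(G)\le2$.

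Let $v$ be a vertex of positive height. Geodesic projection maps $\Omega-\{v\}$ to the link of $v$, and the link folds onto $L$ by forgetting the signs of the generators. The descending orthants at $v$ meet $X$ in a copy of $L$, which this composite maps homeomorphically to $L$ (compare \cite{BB}, Section 8). So $\pi_1(X)\to\pi_1(L)$ is onto.

Suppose that $\gd(G)\le2$. Take for $S$ the image of a finite generating family of $\pi_1(X/G)$. There is then a $G$-map $Y_0\to X$ which is onto on fundamental groups. It extends to a $G$-map $Y_2\to\Omega$, since $\Omega$ is contractible. The image has bounded height, so it misses some vertex $v$ of positive height. We obtain a homomorphism $\pi_1(Y_2)\to\pi_1(L)$ under which $\pi_1(Y_0)$ maps onto $\pi_1(L)$. This contradicts Theorem \ref{criterion}.
\end{proof}

For an example, consider the injective endomorphism $a\mapsto[a,b]$, $b\mapsto[a,b^2]$ of the free group of rank $2$. Give its mapping torus a flag triangulation, and let $L$ be the infinite cyclic cover. Then $L$ is a mapping telescope, so it is aspherical and $\pi_1(L)$ is nontrivial and locally free. It is acyclic because the endomorphism is zero on first homology.

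\section{Refinement of Theorem \ref{criterion}}

To deduce finite presentability we must find rank dominant quotients of $\pi_1(Y_2)$, and then deal with the elements which they fail to detect. Both steps use the fact that $\bb_2(G)=0$ is inherited, exactly, by sufficiently good approximations to $G$. We begin with a matrix form of an argument of Linnell \cite{Li}.

\begin{lem}\label{folner}
Let $\phi:H\to\Z$ be onto, with kernel $N$ and $\phi(t)=1$. If a square matrix $B$ over $\Q H$ is invertible over the skew Laurent series ring $\U(N)((t))$, then it is invertible over $\U(H)$.
\end{lem}

\begin{proof}
Let $B$ have size $n$. We may assume that $0\le\phi\le a$ on its support. Let $\pi$ be the orthogonal projection of $\ell^2(H)^n$ onto the kernel $\mathcal K$ of $B$, and let $\pi_k$ be the projection onto the coordinates with $0\le\phi<k$.

On the image of $\pi_k$, the map $B$ is given by a finite matrix over $\Q N$. By hypothesis its rows are independent over $\U(N)$, so $B$ is injective there. For $\xi\in\mathcal K$, the vector $(\pi_k\xi)B$ is supported where $\phi\in[0,a)\cup[k,k+a)$. Therefore
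\[
k\dim_H\mathcal K=\operatorname{tr}_N(\pi_k\pi\pi_k)\le\dim_N\overline{\pi_k\mathcal K}\le2an .
\]
As $k$ is arbitrary, $\mathcal K=0$.
\end{proof}

Let $\Pi\to G$ be an epimorphism. An \emph{approximation} to $G$ is a family of factorizations $\Pi\to\Lambda_i\to G$, indexed by a directed set, such that each element of $\ker(\Pi\to G)$ is trivial in $\Lambda_i$ for all large $i$. The groups $\Lambda_i$ are otherwise arbitrary; in particular they may have torsion.

When $G$ is locally indicable, the ranks $\rk_{\Lambda_i}$ converge to $\rk_G$ by the approximation theorem of \cite{JLA}. That is not enough here, as Lemma \ref{tower} requires exact vanishing. The following proof uses induction on the complexity of rational expressions, a method due to Hughes and developed in \cite{DHS,JLA}. We include all that is needed.

\begin{prop}\label{stable}
Let $G$ and $\E$ be as in Proposition \ref{field}, and let $(\Lambda_i)$ be an approximation to $G$. For every matrix $B$ over $\Q\Pi$ we have $\rk_{\Lambda_i}(B)=\rk_\E(B)$ for all large $i$.
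\end{prop}

\begin{proof}
Factor the image of $B$ over $\Q G$ as $B_1pB_2$, as in Proposition \ref{field}, and lift the three factors to $\Q\Pi$. For large $i$, the equations $B=B_1pB_2$ and $p^2=p$ hold over $\Q\Lambda_i$, and the coefficients of $1$ in $p$ are the same as over $\Q G$. Hence
\begin{equation}\label{upper}
\rk_{\Lambda_i}(B)\le\rk_{\Lambda_i}(p)=\rk_G(p)\le\rk_\E(B)\qquad\text{for large }i.
\end{equation}

For the reverse inequality we use expressions. An \emph{expression} is a formal term built from monomials $\lambda g$ ($\lambda\in\Q^\times$, $g\in\Pi$) by sums, products and inversions. The elements $g$ which occur are its \emph{letters}. It is \emph{defined} in a ring if evaluating it there requires only units to be inverted. To conjugate an expression is to conjugate its letters.

Each expression $e$ has a square matrix $B_e$, over the group algebra of the subgroup generated by its letters, which is equivalent to $I\oplus(e)$ in every ring where $e$ is defined. This is the usual linearization (\cite{Co}, Section 7.1). One takes $B_e=\left(\begin{smallmatrix}C&\beta\\\alpha&0\end{smallmatrix}\right)$ with $e=\alpha C^{-1}\beta$, where $C$ is block diagonal for a sum, block triangular for a product, and equal to $B_f$ for $e=f^{-1}$.

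Call $e$ \emph{admissible} if it is defined in $\E$. Call it \emph{stable} if, for all large $i$, it is defined in $\U(\Lambda_i)$, and is zero or a unit there according as it is zero or not in $\E$. It suffices to show that admissible expressions are stable. For let $B'$ be a largest square submatrix of $B$ which is invertible over $\E$. The entries of its inverse $B''$ are values of admissible expressions, and the entries of $B'B''-I$ are admissible expressions with value zero. So $B'$ is invertible over $\U(\Lambda_i)$ for large $i$.

\medskip\noindent\emph{Weights.}
Let $\oplus$ and $\otimes$ denote the natural sum and product of ordinals. Define the \emph{weight} of an expression by
\[
|\lambda g|=1,\quad |e+f|=|e|\oplus|f|,\quad |ef|=|e|\otimes|f|,\quad |e^{-1}|=\omega^{\omega^{|e|}}.
\]
All weights are below $\epsilon_0$, so $|e^{-1}|>|e|$. The ordinals below $|e^{-1}|$ are closed under $\oplus$ and $\otimes$.

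Let $\phi$ be a homomorphism to $\Z$ from a group containing the letters of $e$. A monomial $\lambda g$ is \emph{homogeneous} of degree $\phi(g)$. Products and inverses of homogeneous expressions are homogeneous, with the evident degrees. A sum is homogeneous if its summands are homogeneous of the same degree. Call $e$ \emph{reduced} if every $\phi$ which makes it homogeneous vanishes on all its letters.

Any expression $e$ can be rewritten as $e'g$, with $g\in\Pi$ and $e'$ reduced of the same weight, without affecting where it is defined. This follows by recursion from $\lambda g=\lambda\cdot g$ and the rules
\begin{gather*}
e_1g_1+e_2g_2=\big(e_1+e_2\cdot(g_2g_1^{-1})\big)\,g_1,\\
e_1g_1\cdot e_2g_2=\big(e_1\cdot(g_1e_2g_1^{-1})\big)\,g_1g_2,\qquad
(e_1g_1)^{-1}=(g_1^{-1}e_1g_1)^{-1}\,g_1^{-1}.
\end{gather*}

\medskip\noindent\emph{The induction.}
Let $e$ be admissible, and suppose that all admissible expressions of smaller weight are stable. This includes the subterms which are inverted in $e$, so $e$ is defined in $\U(\Lambda_i)$ for large $i$. If $e=0$ in $\E$, then (\ref{upper}) applied to $B_e$ shows that $e$ has rank $0$ over $\Lambda_i$, and so vanishes, for large $i$.

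Suppose that $e\ne0$ in $\E$. We may assume that $e$ is reduced. Let $H\le\Pi$ be generated by its letters. If $H$ has trivial image in $G$, then it has trivial image in $\Lambda_i$ for large $i$, and $e$ takes the same nonzero rational value in all these rings.

Otherwise, local indicability gives an epimorphism $\phi:H\to\Z$ which factors through the image of $H$ in $G$. It therefore factors through the image $H_i$ of $H$ in $\Lambda_i$. Since $e$ is reduced, it is not homogeneous. Let $N=\ker\phi$, let $N_i$ be its image in $\Lambda_i$, and choose $t\in H$ with $\phi(t)=1$. Let $\E_N$ be the division subring of $\E$ generated by the image of $N$. Then $\Q H$ maps to the skew Laurent series rings $\E_N((t))$ and $\U(N_i)((t))$.

The principal ideal domain $\E_N[t^{\pm1}]$ maps to $\E$ and embeds in the division ring $\E_N((t))$. Every square matrix over this domain is equivalent to a diagonal one. So a square matrix over $\Q H$ which is invertible over $\E$ is invertible over $\E_N((t))$. Applying this to the matrices $B_f$, starting with the innermost inverted subterms $f$, we see that $e$ is defined and nonzero in $\E_N((t))$.

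To each subterm $f$ of $e$ we now attach admissible expressions $f_k$ with letters in $N$, indexed by a set $\Sigma(f)\subset\Z$ which is bounded below. They will have the following properties.
\begin{itemize}
\item[(a)] We have $f=\sum f_kt^k$ in $\E_N((t))$. For all large $i$, every $f_k$ is defined in $\U(N_i)$, the term $f$ is defined in $\U(N_i)((t))$, and the same equation holds there.
\item[(b)] $\bigoplus_{k\in I}|f_k|\le|f|$ for every finite $I\subset\Sigma(f)$.
\item[(c)] If $f$ is homogeneous then $\Sigma(f)$ consists of its degree. Otherwise $\Sigma(f)$ has at least two elements.
\end{itemize}
Note that (b) and (c) give $|f_k|<|f|$ for all $k$ when $f$ is not homogeneous.

For a monomial of degree $k$, write $\lambda g=(\lambda gt^{-k})t^k$. For sums and products, add and multiply the series formally. Then (a) and (c) are clear, and (b) follows because $\otimes$ distributes over $\oplus$.

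Consider a subterm $f^{-1}$, and let $k$ be least with $f_k\ne0$ in $\E$. Each $f_j$ has weight at most $|f|<|e|$, and so is stable. Hence, for large $i$, the finitely many $f_j$ with $j<k$ vanish in $\U(N_i)$, while $f_k$ has rank $1$ and is a unit there. In all the rings concerned we then have
\[
f^{-1}=\sum_{n\ge0}(-u^{-1}v)^nu^{-1},\qquad u=f_kt^k,\quad v=\sum_{j>k}f_jt^j .
\]
Each coefficient of this series is a finite sum of products of $-1$ and conjugates of $f_k^{-1}$ and the $f_j$. This gives (a).

If $f$ is homogeneous, the only coefficient is a conjugate of $f_k^{-1}$, and (b) and (c) hold. If not, then $|f_j|<|f|$ for all $j$. So $f_k^{-1}$ and all the $f_j$ have weight less than $|f^{-1}|$, and (b) follows from closure under $\oplus$ and $\otimes$. Should only one coefficient arise, we adjoin $1+(-1)$ as a second, so that (c) holds too.

Since $e$ is not homogeneous, every $e_k$ has weight less than $|e|$ and is stable. So for large $i$ the lowest nonzero coefficient of $e$ in $\U(N_i)((t))$ is a unit. Thus $e$, and with it $B_e$, is invertible over this ring. By Lemma \ref{folner}, $B_e$ is invertible over $\U(H_i)$. Hence $e$ is a unit in $\U(\Lambda_i)$, completing the induction.
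\end{proof}

\begin{thm}\label{main}
Let $G$ be a group with $\gd(G)\le2$ and $\bb_2(G)=0$. Then $G$ is coherent.
\end{thm}

\begin{proof}
Both hypotheses pass to subgroups. So we assume that $G$ is finitely generated, and show that it is finitely presented. We use the notation of Section \ref{kernels}.

We have $H_2(Z;\U(G))=0$, so $G$ is locally indicable by Lemma \ref{tower}. Thus Propositions \ref{field} and \ref{stable} apply to $G$. The boundary matrix of any finite subcomplex $Z_k$ has independent rows over $\U(G)$, and hence over $\E$, since $\rk_\E\ge\rk_G$. Taking $\Pi=\pi_1(Z_k)$ in Proposition \ref{stable} gives
\begin{equation}\label{vanish}
H_2(Z_k;\U(\Lambda_i))=0\quad\text{for large }i,
\end{equation}
for every approximation $(\Lambda_i)$. We use two approximations, both indexed by the finite subcomplexes $Z_i\supset Z_k$. One is $\pi_1(Z_i)$. The other is $\pi_1(Z_i)/\rad(\pi_1Z_i)$, which maps to $G$ because $\rad(G)=1$.

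Let $D$ be the division ring of (A). As $R_S$ is a summand of $C_2(Y)$ and $H_2(Z;D)=0$, the space $D\otimes R_S$ embeds in the finite-dimensional space $D\otimes C_1(Y_0)$. So the projective module $R_S$ is finitely generated, as in the proof of Proposition \ref{field}. This is the $FP_2$ property of \cite{JL}, and it allows us to choose $Z_1\subset Z_2$ as in Section \ref{kernels}.

Choose $Z_3\supset Z_2$, and put $\Lambda_3=\pi_1(Z_3)/\rad(\pi_1Z_3)$. By (\ref{vanish}), if $Z_3$ is large enough then $H_2(Z_1;\U(\Lambda_3))=0$. We may also arrange that $\pi_1(Z_0)$ and $\pi_1(Z_2)$ have the same image $\Lambda$ in $\Lambda_3$, since this requires only finitely many relations of $G$.

We claim that $\Lambda$ satisfies the hypotheses of Proposition \ref{field}. It is locally indicable by Lemma \ref{tower}(i). Let $\widehat Z_3$ be the cover of $Z_3$ with deck group $\Lambda_3$, and consider the map $\delta$ of (\ref{delta}) for this cover. Regard it as a map of free modules over the locally indicable group $N=\ker(\Lambda_3\to G)$. Then $\delta_N$ is a restriction of the corresponding map for $Y$, and so is injective. By the Remark after Lemma \ref{descent}, $\delta$ is injective.

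If $\dbar c=0$ then $\delta(c-rc)=0$, so $c=rc$. Thus $\ker\dbar$ is the image of $r$, which is a direct summand of $C_2(\widehat Z_1)$. Since $H_1(\widehat Z_3;\Q)=0$, the boundary map sends $\ker\dbar$ onto $H_1(\widehat Z_0)$. By the choice of $Z_3$, this boundary map is injective, and remains so on tensoring with $\U(\Lambda_3)$. So $H_1(\widehat Z_0)$ is projective, and
\[
\U(\Lambda_3)\otimes H_1(\widehat Z_0)\longrightarrow\U(\Lambda_3)\otimes C_1(\widehat Z_0)
\]
is injective.

Now $\widehat Z_0$ is a disjoint union of Cayley graphs of $\Lambda$. So $H_1(\widehat Z_0)$ is induced from the rational relation module of $\Lambda$, and contains that module as a $\Q\Lambda$-summand. The relation module is therefore projective, whence $\cd_\Q(\Lambda)\le2$. The injectivity just displayed says that $H_2(\Lambda;\U(\Lambda_3))=0$, whence $\bb_2(\Lambda)=0$. This proves the claim.

Thus $\Lambda$ is rank dominant. Applying Theorem \ref{criterion} to $\pi_1(Y_2)\to\Lambda$, we find that $\pi_1(Y_0)$ maps into $\rad(\pi_1Z_3)$.

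By (\ref{vanish}) again, there is $Z_4\supset Z_3$ with $H_2(Z_3;\U(\pi_1Z_4))=0$. By Lemma \ref{tower}(ii), $\rad(\pi_1Z_3)$ has trivial image in $\pi_1(Z_4)$. Hence so does $\pi_1(Y_0)$, which is the kernel of $\pi_1(Z_0)\to G$. The map $\pi_1(Z_0)\to\pi_1(Z_4)$ therefore induces a section of $\pi_1(Z_4)\to G$. So $G$ is a retract of a finitely presented group, and is finitely presented.
\end{proof}

Asphericity need not be assumed separately. If $Z$ is a connected $2$-complex whose universal cover has vanishing second $L^2$-Betti number, then $H_2(\widetilde Z)\subset H_2(Z;\U(\pi_1Z))=0$. So $Z$ is aspherical, and $\pi_1(Z)$ is coherent. The Euler--Poincar\'e formula turns this into a criterion involving only the first $L^2$-Betti number.

\begin{corollary}\label{deficiency}
Let $G$ be an infinite group with a presentation having $n$ generators and $m$ relators. If $\bb_1(G)=n-m-1$, then $G$ is coherent. In particular, every group of deficiency one with $\bb_1(G)=0$ is coherent.
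\end{corollary}

\begin{proof}
For the presentation complex $Z$ we have $1-n+m=\bb_2(\widetilde Z)-\bb_1(G)$, so $\bb_2(\widetilde Z)=0$.
\end{proof}

Two known theorems are special cases. The Corollary applies to nontrivial torsion-free one-relator groups, by the computation of Dicks and Linnell \cite{DL}. It also applies to mapping tori of injective endomorphisms of finitely generated free groups, by L\"uck's vanishing theorem for mapping tori (\cite{Lu}, Theorem 1.39). So the coherence theorems of \cite{JL} and \cite{FH} for these groups follow from a single argument, which uses neither the Magnus hierarchy nor folding.

\begin{thebibliography}{99}\small

\bibitem{Ad} J.\,F. Adams, \emph{A new proof of a theorem of W.\,H. Cockcroft}, J. London Math. Soc. 30 (1955).

\bibitem{BB} M. Bestvina, N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

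\bibitem{Bro} K.\,S. Brown, \emph{Cohomology of Groups}, Springer (1982).

\bibitem{Co} P.\,M. Cohn, \emph{Free Ideal Rings and Localization in General Rings}, Cambridge Univ. Press (2006).

\bibitem{Cr} J. Crisp, \emph{On the CAT(0) dimension of 2-dimensional Bestvina--Brady groups}, Algebr. Geom. Topol. 2 (2002), 921--936.

\bibitem{DHS} W. Dicks, D. Herbera, J. S\'anchez, \emph{On a theorem of Ian Hughes about division rings of fractions}, Comm. Algebra 32 (2004).

\bibitem{DL} W. Dicks, P.\,A. Linnell, \emph{$L^2$-Betti numbers of one-relator groups}, Math. Ann. 337 (2007).

\bibitem{DS} W. Dicks, E.\,D. Sontag, \emph{Sylvester domains}, J. Pure Appl. Algebra 13 (1978).

\bibitem{Ec} B. Eckmann, \emph{Cyclic homology of groups and the Bass conjecture}, Comment. Math. Helv. 61 (1986).

\bibitem{FH} M. Feighn, M. Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. 149 (1999).

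\bibitem{FLS} S.\,P. Fisher, M. Linton, P. S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

\bibitem{FS} S.\,P. Fisher, P. S\'anchez-Peralta, \emph{On the top-dimensional $L^2$-Betti number of residually poly-$\Z$ groups}, arXiv:2601.18594.

\bibitem{Ge} S.\,M. Gersten, \emph{Subgroups of word hyperbolic groups in dimension 2}, J. London Math. Soc. 54 (1996).

\bibitem{Gr} J. Gr\"ater, \emph{Free division rings of fractions of crossed products of groups with Conradian left-orders}, Forum Math. 32 (2020).

\bibitem{HL} F. Henneke, D. L\'opez-\'Alvarez, \emph{Pseudo-Sylvester domains and skew Laurent polynomials over firs}, J. Algebra Appl. 21 (2022).

\bibitem{Ho} J. Howie, \emph{On pairs of 2-complexes and systems of equations over groups}, J. Reine Angew. Math. 324 (1981).

\bibitem{HS} J. Howie, H.\,R. Schneebeli, \emph{Homological and topological properties of locally indicable groups}, Manuscripta Math. 44 (1983).

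\bibitem{JL} A. Jaikin-Zapirain, M. Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. 201 (2025); arXiv:2303.05976.

\bibitem{JLA} A. Jaikin-Zapirain, D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020); arXiv:1810.12135.

\bibitem{LN} I.\,J. Leary, B.\,E.\,A. Nucinkis, \emph{Some groups of type VF}, Invent. Math. 151 (2003).

\bibitem{Li} P.\,A. Linnell, \emph{Zero divisors and $L^2(G)$}, C. R. Acad. Sci. Paris S\'er. I 315 (1992).

\bibitem{Lu} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer (2002).

\bibitem{Ma} P. Malcolmson, \emph{Determining homomorphisms to skew fields}, J. Algebra 64 (1980).

\bibitem{OA} OpenAI, \emph{A finitely generated counterexample to the Eilenberg--Ganea conjecture}, preprint (2026), github.com/openai/math.

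\bibitem{SP} P. S\'anchez-Peralta, \emph{Simon's knot genus problem and Lewin 3-manifold groups}, arXiv:2603.26580.

\bibitem{Wi} D.\,T. Wise, \emph{An invitation to coherent groups}, in: What's Next? The Mathematical Legacy of William P. Thurston, Princeton Univ. Press (2020).

\end{thebibliography}

\end{document}
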